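# Critical bootstrap percolation need not have a sharp metastability threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every two-dimensional critical bootstrap percolation model, the logarithm of the infection time is known up to a constant factor. It has been conjectured that the rescaled logarithm always converges. We disprove this conjecture, with a model that has the same stable directions and difficulty as the Duarte model. In every dimension $d\ge3$ we prove a stronger failure: a model with the stable directions of the two-neighbour model can have no critical exponent at all.

## 1. Introduction

An *update family* $\mathcal U$ is a finite collection of finite non-empty subsets of $\mathbb Z^d\setminus\{0\}$, called *rules*. Starting from $A_0=A$, put
$$A_{t+1}=A_t\cup\{u: u+X\subset A_t\text{ for some }X\in\mathcal U\},\qquad [A]=\bigcup_t A_t .$$
Each site belongs to $A$ independently with probability $p$. Let $\tau$ be the infection time of the origin in $\mathbb Z^d$. The torus $\mathbb Z_L^d$ *percolates* if it is eventually fully infected. Let $L_c(p)$ be the least $L$, and $p_c(L)$ the least $p$, for which this has probability at least $1/2$.

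A unit vector $u$ is *stable* if no rule lies in $\{x:\langle x,u\rangle<0\}$. A planar family is *critical* if every open semicircle contains a stable direction and some semicircle contains only finitely many [8].

### Previous results

Bollobás, Duminil-Copin, Morris and Smith [6] proved that every critical planar family satisfies, with high probability (whp) as $p\to0$,
$$\log\tau=\Theta\big(p^{-\alpha}\log^{\gamma}(1/p)\big).\tag{1}$$
The positive integer $\alpha$ is the *difficulty* of the family. One has $\gamma=0$ for *balanced* families and $\gamma=2$ for *unbalanced* ones.

The implicit constant in (1) is known to converge for:

- the two-neighbour model (Holroyd [12]);
- an anisotropic model (Duminil-Copin and van Enter [9]);
- the Duarte model (Bollobás, Duminil-Copin, Morris and Smith [7]);
- all symmetric, voracious, isotropic families (Duminil-Copin and Hartarsky [10]).

The last is the most general result of this kind. The general statement is Conjecture 6.1 of [10].

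**Sharp threshold conjecture.** *For every critical planar family, $p^{\alpha}\log\tau/\log^\gamma(1/p)$ converges in probability to a constant as $p\to0$.*

In three dimensions, Blanquicett [4, 5] determined $\log L_c$ up to a constant factor for many anisotropic models. In [4] he describes an analogue of (1) for $d\ge3$ as a challenging open problem.

Balister, Bollobás, Morris and Smith [2] proved that every critical family has $p_c(L)=(\log_{(r-1)}L)^{-\Theta(1)}$. Here $\log_{(r-1)}$ is an iterated logarithm, and $r$ depends only on the stable set. They also announced that for $r<d$ the exponent, "if it exists", is in general uncomputable [2, 3].

### New results

Write $\phi=\phi(p)=p^{-1}\log^2(1/p)$.

**Theorem 1.** *The sharp threshold conjecture is false. There are an unbalanced critical planar family of difficulty $1$, a constant $\mu>0$, and two sequences of densities tending to $0$, such that:*

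- *along the first, $\log L_c\le1.2\,\mu\phi$, and whp $\log\tau\le1.2\,\mu\phi$;*
- *along the second, $\log L_c\ge1.4\,\mu\phi$, and whp $\log\tau\ge1.4\,\mu\phi$.*

*Moreover, $p_c(L)\log L/(\log\log L)^2$ does not converge.*

**Theorem 2.** *For every $d\ge3$ there is a family with stable set $\{\pm e_1,\dots,\pm e_d\}$ such that*
$$\liminf_{p\to0}\frac{\log\log L_c(p)}{\log(1/p)}\le330,\qquad \limsup_{p\to0}\frac{\log\log L_c(p)}{\log(1/p)}\ge360 .$$

This is the stable set of the two-neighbour model, so the family is critical with $r=2$. Thus (1) has no analogue for general critical families when $d\ge3$, even if one allows errors $p^{o(1)}$. Neither the $\Theta$ in (1) nor the $\Theta(1)$ in [2] can in general be replaced by a limit.

The difficulty $\alpha$ in (1) is computable [11]. The constant cannot even be approximated.

**Corollary 3.** *No algorithm takes an arbitrary critical planar family and returns a number within $5\%$ of some limit point of $p^\alpha\log L_c/\log^\gamma(1/p)$.*

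Our families are built for the purpose. The conjecture remains open for balanced families.

### Idea of the proof

As in the Duarte model, infection travels rightwards in vertical fronts. A front of height $xp^{-1}\log(1/p)$ survives for about $p^{-x}$ columns. It gains a row when it meets both a *signal* and $\beta$ suitably placed infections. The cost of nucleation is therefore proportional to the height at which a front lives long enough to meet signals.

Signals are produced by a Turing machine that runs in the wake of the front and switches a lamp on and off for longer and longer periods. The machine has time for about $1/p$ steps. Depending on the lamp, signals appear at rate about $p^k$ or at rate below $p^{1.7k}$, where $k\gg\beta$ is a constant.

The main difficulty is the lower bound. The process is monotone and translation invariant, so a fully infected patch contains every machine state and every signal. A nucleating droplet can afford many such patches. We must show that false signals cannot be sustained for long.

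The idea of putting Turing machines inside update families comes from the announcement [3]; see also [13] for non-monotone automata. Our use of a minimal large witness goes back to Aizenman and Lebowitz [1]. The only external tool in the estimates is Harris's inequality: two increasing events, or two decreasing events, are positively correlated.

Throughout, $p$ is sufficiently small. The constants $c>0$ and those in $O(\cdot)$ may depend on the family.

## 2. A machine that produces signals

### 2.1 Clocks

A *clock* is a deterministic Turing machine with tape cells $0,1,2,\dots$. It starts at cell $0$ on a blank tape and runs forever. Some tape symbols are designated *lit*. Let $\Lambda$ be the set of times at which cell $0$ is lit, and let $s(t)$ be the rightmost cell visited by time $t$. Call $p$

- *bright* if $|\Lambda\cap[0,1/p]|\ge1/(2p)$;
- *dark* if $|\Lambda\cap[0,p^{-400}]|\le p^{-1/10}$.

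**Lemma 4.** *There is a clock with $s(t)=O(\log t)$ that has arbitrarily small bright densities and arbitrarily small dark densities.*

*Proof.* The clock runs in stages $j=1,2,\dots$. In stage $j$ it lights cell $0$ if $i!\le j<(i+1)!$ for some even $i$, and turns it off otherwise. It then counts in binary to $2^j$ on other cells.

This can be done in $O(j)$ cells, so stage $j$ lasts between $2^j$ and $2^{O(j)}$ steps. Hence $s(t)=O(\log t)$, and the lamp switches at times $t_i=2^{\Theta(i!)}$. If $i$ is large and the lamp is turned off at time $t_i$, then $1/t_i$ is bright and $t_i^{-10}$ is dark. ∎

Fix any clock. Describe its configuration at time $t$ by a word $\xi_t(0),\dots,\xi_t(s(t))$. Each *letter* records the tape symbol, the control state if the head is there, and whether the cell is the first or last of the word.

The letter $\xi_{t+1}(i)$ is determined by those of $\xi_t(i-1),\xi_t(i),\xi_t(i+1)$ that exist. This gives a finite list of *tape deductions* of the form "if these cells carry these letters at time $t$, then cell $i$ carries this letter at time $t+1$". The end markers in the hypotheses certify that any omitted cell does not exist. Thus a deduction whose hypotheses hold in the true run has a true conclusion, and the whole run can be deduced from $\xi_0(0)$.

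### 2.2 Coding

Let $k$ be a positive multiple of $200$, and put $K=k/200$ and $m=200k$. A *symbol* is a letter or one of $k+1$ *counters* $\mathsf c_0,\dots,\mathsf c_k$.

Choose an integer $M$ and the following disjoint subsets of $[0,M)$:

- a *start pattern* $S$ of size $k$;
- a set of *sensors* $\{b_1,\dots,b_k\}$;
- a *code* $C_\sigma$ of size $2m$ for every symbol $\sigma$.

Let $E$ be their union. We require:

**(C1)** The differences $e-f$, for distinct $e,f\in E$, are distinct modulo $M$, and none is $\pm1$ modulo $M$.

**(C2)** $K$ divides $M$, and each of the sets $S$ and $C_\sigma$ has at least $200$ elements in every residue class modulo $K$.

To achieve this, choose positive integers with the required residues, each at least three times the previous one. Then let $M$ be a multiple of $K$ exceeding twice the largest.

Identify $e\in E$ with $(e,0)\in\mathbb Z^2$. The *class* of a site or column is its first coordinate modulo $M$. Write $C_*=C_{\mathsf c_k}$. A *signal* is an infected translate of $C_*$.

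Fix an integer $H\ge2$. For $z\in\mathbb Z^2$ put
$$z(i,t)=z+\big(2Mi-4M(t+1),\;H(t+1)\big).$$
Relative to $z$, say that $\sigma$ is *present at $(i,t)$* if $z(i,t)+C_\sigma$ is infected. We use the following deductions.

1. If $z+S$ is infected, then $\xi_0(0)$ and $\mathsf c_0$ are present at $(0,0)$.
2. The tape deductions.
3. If $\mathsf c_j$ is present at $(i,t)$, then it is present at $(i,t+1)$.
4. If $\mathsf c_{j-1}$ and a lit letter are present at $(i,t)$, and $z(i,t)+b_j$ is infected, then $\mathsf c_j$ is present at $(i,t+1)$.

For each deduction and each site $u$ of its conclusion, take the set of sites in its hypotheses and translate it by $-u$. These sets form a finite family $\mathcal V_H$. Every $X\in\mathcal V_H$ lies in $[1,7M]\times\{-H\}$ and contains a translate of $S$ or of a code.

**Lemma 5.** *Let $p$ be bright and $t_*=\lfloor1/p\rfloor+1$. With probability at least $cp^k$, the rules $\mathcal V_H$ produce the signal $z(0,t_*)+C_*$, using only sites within distance $O(1/p)$ of $z$ in the rows $z_2,z_2+H,\dots,z_2+(t_*+1)H$.*

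*Proof.* Split $\Lambda\cap[0,1/p]$ into $k$ consecutive groups of size at least $\lfloor1/(2kp)\rfloor$. Require that $z+S\subset A$, and that for each $j$ some $t$ in the $j$th group has $z(0,t)+b_j\in A$. This has probability at least $cp^k$. The deductions then reproduce the run and raise the counter to $\mathsf c_k$. ∎

### 2.3 Soundness

Declare at most $k/50$ classes to be *heavy*. A site is *given* if it is in $A$ or in a heavy class. We show that the simulation tolerates sparse noise even when all heavy classes are fully infected.

Relative to $z$, the following symbols are *legitimate*:

- the letter $\xi_t(i)$ at $(i,t)$, for $t\ge0$ and $0\le i\le s(t)$;
- the counter $\mathsf c_j$ at $(0,t)$, for $t\ge0$, if there are $t_1<\dots<t_j<t$ in $\Lambda$ such that $z(0,t_a)+b_a$ is given for every $a\le j$.

Let $\Gamma(z)$ be the union of the sets $z(i,t)+C_\sigma$ over all legitimate symbols. Call $z$ a *spark* if $|A\cap(z+S)|\ge0.97k$.

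**Lemma 6.** *Let $\Gamma=\Gamma(z)$ or $\Gamma=\varnothing$. Call a set* tame *if each of its sites is given or in $\Gamma$, and fewer than $m$ of its sites are in $A$.*

*(a) If $w+C_\sigma$ is tame, then $\Gamma=\Gamma(z)$ and $w=z(i,t)$ for some $(i,t)$ at which $\sigma$ is legitimate.*

*(b) If $X\in\mathcal V_H$ and $u+X$ is tame, then either $u\in\Gamma$, or $u+X=z'+S$ for a spark $z'$ with $u\in\Gamma(z')$.*

*(c) No two sites of $\Gamma$ differ by $(M,0)$, $(1,0)$ or $(0,1)$.*

*Proof.* Suppose that $w+e=z(i,t)+f$ with $e,f\in E$. Then $f-e\equiv w_1-z_1\pmod M$. If $w_1\not\equiv z_1$, this determines $e$ by (C1), so $w+E$ meets $\Gamma$ at most once. If $w_1\equiv z_1$, then $e=f$ and $w=z(i,t)$. Also, $w+E$ has at most $k/50$ heavy sites.

If the conclusion of (a) failed, $w+C_\sigma$ would therefore have at most $1+k/50+m<2m$ sites. This proves (a).

For (b), suppose first that $X$ comes from deduction 1, so that $u+X=z'+S$. This set meets $\Gamma$ at most once. Hence at least $k-1-k/50\ge0.97k$ of its sites are in $A$. So $z'$ is a spark, and $u\in\Gamma(z')$.

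Every other deduction has a symbol among its hypotheses. By (a), all these symbols are legitimate relative to $z$. A sensor in the hypotheses then has the form $z(i,t)+b_j$. It is not in $\Gamma$, so it is given. The conclusion is therefore legitimate, and $u\in\Gamma$.

Part (c) follows from (C1), from $H\ge2$, and from the spacing $2M$ between cells. ∎

An *echo* based at $z$, of duration $t$, is a set consisting of $0.97k$ sites of $z+S$ and $0.97k$ sites $z(0,t_j)+b_j$, with distinct indices $j$ and times $t_j\in\Lambda\cap[0,t)$. Its $1.94k$ sites lie in distinct classes. The definitions give two facts.

**(E1)** If $z$ is a spark and $\mathsf c_k$ is legitimate at $(0,t)$, then $A$ contains an echo based at $z$ of duration $t$.

**(E2)** If $p$ is dark, there are $O(p^{-0.1k})$ possible echoes based at $z$ of duration at most $p^{-400}$.

By (C1), two distinct translates of $S$ share at most one site.

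## 3. The planar family

Take $k=10^7$ and $\beta=10^5$. With $M$ as above, put
$$T=1000M,\qquad R=1001\cdot2^T,\qquad H=1000\cdot2^T\,T,\qquad \mu=\frac{\beta k}{2R},$$
$$P=\{1000\cdot2^T i+2^i-1:\ 0\le i<T\}.$$
Then $0\in P\subset[0,H)$ and $TR/H=1.001$. Consecutive elements of $P+H\mathbb Z$ differ by at most $R$. The positive differences of $P$ are distinct, as one sees modulo $2^T$. Hence distinct translates of $P$ share at most one element.

A *track* is the set of sites of one class in one row. Put
$$\rho_j(u)=\{u-(iM,0):1\le i\le j\}.$$
We call $\rho_{2m}(u)$ the *long tail* of $u$, and $\rho_\beta(u)$ its *short tail*.

The family $\mathcal U$ has four kinds of rule.

| Kind | Rule | Parameters |
|---|---|---|
| down | $\rho_{2m}(0,0)\cup\{(0,j)\}$ | $1\le j\le R$ |
| up | $\rho_{2m}(0,0)\cup\rho_{2m}(0,-j)\cup\{(0,-j)\}$ | $1\le j\le R$ |
| compute | $X\cup\bigcup_{q\in P}\rho_{2m}(-b,q)$ | $X\in\mathcal V_H,\ 0\le b<M$ |
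| grow | $\rho_\beta(0,0)\cup\big((a,-j)+C_*\big)$ | $1\le a\le2mM,\ 1\le j\le2H$ |

Down and up rules are *front rules*, and the site $(0,\pm j)$ is their *helper*. The *message* of a compute rule is $X$, and that of a grow rule is $(a,-j)+C_*$. The tails displayed in a rule are its *listed tails*.

Let $D$ bound the $\ell^\infty$-diameter of $X\cup\{0\}$ for all $X\in\mathcal U$. A *$j$-cluster* is a set of $j$ sites of diameter at most $D$. Every rule contains an $m$-cluster. Every message lies in $[1,D]\times[-D,-1]$, so
$$x>0\quad\text{and}\quad x+Dy\le0\qquad\text{for all }(x,y)\text{ in a message.}\tag{2}$$

Every rule contains a site on the negative horizontal axis and a site with non-negative first coordinate. So $e_1$ and all $u$ with $u_1\le0$ are stable. The front rules make every other direction unstable. This is the stable set of the Duarte model.

One infection adjacent to the half-plane $\{x<0\}$ infects its whole column. In the terminology of [6], $e_1$ has difficulty $1$, and the non-isolated stable directions have infinite difficulty. Thus $\mathcal U$ is critical and unbalanced, with $\alpha=1$.

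## 4. Bright densities

**Proposition 7.** *Let $L=\lfloor e^{1.2\mu\phi}\rfloor$. As $p\to0$ through bright values, whp $\tau\le L$, and whp $\mathbb Z_L^2$ percolates.*

*Proof.* Call a site *ready* if its long tail is infected. A *front* at column $x$ is a finite set $Y$ of rows, with consecutive gaps at most $R$, such that $(x,y)$ is ready for all $y\in Y$. We use two observations.

*Advancing.* If $A$ meets $\{x\}\times[\min Y,\max Y]$, the front rules infect $\{x\}\times Y$ within $|Y|$ steps. Then $Y$ is a front at column $x+M$.

*Adding a row.* Suppose that $(x,\bar y)+C_*$ is a signal, that $1\le y-\bar y\le2H$, and that the short tail of $(x-2mM,y)$ is infected. Then $2m$ applications of grow rules make $(x,y)$ ready.

**Step 1: a seed.** Let $0=y_0<y_1<\cdots$ be the non-negative elements of $P+H\mathbb Z$. Let $j_0$ be least such that
$$y_{j_0}\ge h_0:=1.1\,kp^{-1}\log(1/p).$$
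Require $A$ to contain the short tails of $(-2mM,y_j)$ for $j\le j_0$, and the sets $(0,tH-1)+C_*$ for $0\le t\le y_{j_0}/H$. Then $\{y_0,\dots,y_{j_0}\}$ becomes a front at column $0$.

Since $2m\le T$, the number of required sites is at most
$$(\beta+1)Th_0/H+O(1)\le1.11\,\beta k\log(1/p)/(pR).$$
So the seed has probability at least $e^{-2.22\mu\phi}$.

**Step 2: free growth.** Put $J=\lceil p^{-3}\rceil$ and $w=M\lceil p^{-k-\beta-2}\rceil$. A column misses $A$ in the rows $[0,y_{j_0}]$ with probability at most $p^{1.1k}$. Since $0.1k>\beta+5$, whp no column in $[0,Jw]$ does so. The front then advances through all these columns, keeping any rows it gains.

For $1\le i\le J$, we add the row $y=y_{j_0+i}$ between columns $(i-1)w$ and $iw$. Let $\bar y$ be the multiple of $H$ with $H\le y-\bar y<2H$. A *trial* at a column $x\in M\mathbb Z$ succeeds if both of the following hold:

- the event of Lemma 5 occurs for the point $z$ with $z(0,t_*)=(x,\bar y)$;
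- the short tail of $(x-2mM,y)$ lies in $A$.

Since $h_0\gg1/p$, the machine works in rows $y'\in H\mathbb Z\cap[0,\bar y]$. For each such $y'$, the rows $y'+P$ already belong to the front. So, for a trial contained in this stretch of columns, compute rules carry out every required step of $\mathcal V_H$. A successful trial therefore adds the row $y$.

The stretch contains at least $cpw$ trials on disjoint sets of sites, and each succeeds with probability at least $cp^{k+\beta}$. All fail with probability at most $e^{-c/p}$. Hence whp every stretch contains a successful trial.

By Harris's inequality, there is thus a rectangle with sides $p^{-O(1)}$ inside which the process creates a front of class $0$ with $J$ rows, with probability at least $\frac12e^{-2.22\mu\phi}$. Call this event $\mathcal E$.

**Step 3: reaching the origin.** Put $L'=\lceil e^{1.15\mu\phi}\rceil$, $L''=\lceil p^{-4m}\rceil L'$ and $Q=[-L/3,L/3]^2$. With probability at least $1-\exp(-p^{-3/2})$, the following all hold.

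1. Every vertical segment of $J$ sites in $Q$ meets $A$.
2. Any $\lceil p^{-3m}\rceil$ consecutive sites of a track in $Q$ include a long tail contained in $A$.
3. A translate of $\mathcal E$ by a vector of $M\mathbb Z\times\mathbb Z$ occurs inside $[-2L'',-2L''+L']\times[1,L']$.

Indeed, the three failure probabilities are at most $L^2\exp(-p^{-2})$, $L^2\exp(-cp^{-m})$ and $\exp(-p^{O(1)}e^{0.08\mu\phi})$.

Take the front supplied by item 3. By item 1 it keeps advancing. By item 2, within $O(p^{-3m})$ columns the row just below it is ready. Add that row, discard the top row, and repeat. After at most $L'$ repetitions the front contains row $0$, and it is still to the left of the origin. It then advances through the origin.

This takes at most $p^{-O(1)}L''\le L$ steps and uses only sites of $Q$. So $\tau\le L$ whp. Since $L^2\exp(-p^{-3/2})\to0$, a union bound over the sites of the torus gives percolation. ∎

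## 5. Dark densities

**Proposition 8.** *Let $L\le e^{1.4\mu\phi}$. As $p\to0$ through dark values, whp $\tau>L$, and whp $\mathbb Z_L^2$ does not percolate. Both statements are uniform in $L$.*

In this section $p$ is dark. Put
$$n=\left\lceil\frac{1.5\,k\log(1/p)}{pR}\right\rceil,\qquad h=2D(n+2),$$
$$\ell_1=\lceil p^{-101}\rceil,\qquad \ell=\lceil p^{-430}\rceil,\qquad W=\lceil p^{-1.7k}\rceil .$$
Thus $h\ll\ell_1\ll\ell\ll W$. Let $B=[-3W,3W]\times[0,h]$.

### 5.1 Histories and their cost

A *history* $F$ is a finite sequence of distinct sites $u_i\notin A$, with rules $X_i$ such that
$$u_i+X_i\subset A\cup\{u_1,\dots,u_{i-1}\}.$$
We speak of front, compute and grow sites according to their rules. The listed tails, helper and message of $u_i$ are those of $X_i$, translated by $u_i$. The history *fits* if its sites lie in $[-2W,2W]\times[2D,h-2D]$.

A track is *used* if it contains a listed tail of a site of $F$. It is *paid* if it contains such a tail that lies entirely in $A$. The *cost* $N(F)$ is the number of paid tracks. Appending one site raises the cost by at most $T$.

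The *zone* of a class $a$ is
$$Z_a=\bigcup\big\{[y,y+R]:\text{ the track of class }a\text{ in row }y\text{ is used}\big\}.$$
The row of a front site of class $a$, and the row of its helper, both lie in $Z_a$.

Call a collection $Z=(Z_a)_{a\in\mathbb Z_M}$ of subsets of $[0,h]$ *admissible* if
$$\prod_a(1-p)^{|Z_a|}\ge p^{1.6k}.$$

**Lemma 9.** *Every row containing a used track contains a paid track. In particular, $F$ meets at most $N(F)$ rows. If $F$ fits and $N(F)\le n+T$, then its zones are admissible.*

*Proof.* Among the listed tails in a given row, take one whose right end is leftmost. Every site of $F$ has a listed tail strictly to its left in its own row. So the chosen tail contains no site of $F$, and hence lies in $A$. This proves the first two assertions.

Call a row a *machine row* if it contains a compute site. Front and grow sites have a listed tail in their own track. The same argument therefore shows that every used track is paid or lies in a machine row.

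Write $N=N(F)$. Let $Y$ be a maximal set of machine rows at mutual distance at least $2R$. For $y\in Y$, each row of $y+P$ contains a used track, hence a paid one. There are at most $T/2$ elements $y'\in Y$ with $0<y-y'<H$, and each such $y'+P$ meets $y+P$ at most once. Going through $Y$ in increasing order, each element thus contributes at least $T/2$ new rows with a paid track. So $|Y|\le2N/T$.

By maximality, the intervals $[y,y+R]$ over all machine rows cover at most $5R|Y|$ rows. Therefore
$$\sum_a|Z_a|\le(R+1)N+10MRN/T\le1.02\,RN.$$
For $N\le n+T$ this is at most $(1.53+o(1))kp^{-1}\log(1/p)$, which gives admissibility. ∎

### 5.2 Walls

Fix an admissible $Z$. A column $x$ of class $a$ is a *gap* if $A$ misses $\{x\}\times Z_a$. Declare $a$ *heavy* if $(1-p)^{|Z_a|}<p^{100}$. There are at most $0.016k$ heavy classes, so Lemma 6 applies. The *colour* of a site or column is its first coordinate modulo $K$.

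Let $\mathcal C$ be a set of classes. A *wall for $\mathcal C$* is an interval of columns $I=[x_0,x_0+3\ell_1)$ such that:

1. $A\cap(I\times[0,h])$ contains no $200$-cluster;
2. for some colour, all columns of that colour in $[x_0,x_0+M)$ are gaps;
3. every class in $\mathcal C$ has a gap in the first third of $I$.

Item 2 will stop all computation, because every message needs sites of every colour. Once computation has stopped, each class is stopped by its own next gap.

**Lemma 10.** *A fitting history with zones $Z$ has no site with class in $\mathcal C$ in the middle third of a wall for $\mathcal C$.*

*Proof.* Let
$$\Delta=\{(x,y):0\le y\le h,\ x\ge x_0,\ x+Dy<x_0+3\ell_1\}.$$
This set lies in $I\times[0,h]$ and contains the first two thirds of that rectangle.

Call $u\in F\cap\Delta$ *forbidden* if it is a compute or grow site, or if its class has a gap $g\le u_1$ in the first third of $I$. Every site of $F\cap\Delta$ of the colour in item 2 is forbidden. It suffices to show that no site is forbidden. Suppose otherwise, and let $u$ be the first one in the history.

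Suppose that $u$ is a compute or grow site. By (2), its message lies in $\Delta$. By (C2), the message contains $200$ sites of the colour in item 2. None is an earlier site of $F$, so all lie in $A$. This contradicts item 1.

So $u$ is a front site, and its class has a gap $g\le u_1$ as above. If $u_1=g$, the helper of $u$ is not in $A$, because $g$ is a gap. The helper is then an earlier forbidden site, which is impossible.

If $u_1>g$, every site of the long tail of $u$ with first coordinate at least $g$ lies in $A$, since otherwise it would be an earlier forbidden site. If the tail reaches column $g$, this contradicts the fact that $g$ is a gap. If it does not, this contradicts item 1. ∎

Let $\mathcal G$ be the event that, for every admissible $Z$:

- every interval of $\ell$ columns of $B$ contains a wall for the non-heavy classes;
- every interval of $W$ columns of $B$ contains a wall for all classes.

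**Lemma 11.** $\mathbb P(\mathcal G^c)\le\exp(-p^{-2})$.

*Proof.* Fix $Z$ and an interval of $3\ell_1$ columns. Item 1 fails with probability $O(\ell_1hp^{200})=o(1)$. For the non-heavy classes, item 3 fails with probability at most $M(1-p^{100})^{\lfloor\ell_1/M\rfloor}=o(1)$. By admissibility, one of the $K$ colours satisfies item 2 with probability at least $p^{1.6k/K}=p^{320}$.

These events are decreasing. By Harris's inequality, the interval is a wall for the non-heavy classes with probability at least $p^{320}/2$. By requiring instead that its first $M$ columns all be gaps, we see that it is a wall for all classes with probability at least $p^{1.6k}/2$.

Disjoint intervals are independent. So a given interval of $\ell$ columns, or of $W$ columns, lacks the required wall with probability at most $\exp(-p^{-8})$. There are $O(W)$ intervals and at most $2^{M(h+1)}$ choices of $Z$. A union bound completes the proof. ∎

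### 5.3 Growth needs a rare event nearby

An *alarm* is a subset of $B$ of one of the following types:

1. an $m$-cluster;
2. the union of $0.97k$ sites of $z+S$ and $0.97k$ sites of $z'+S$, where $z\ne z'$ and $|z_1-z_1'|\le2\ell$;
3. an echo of duration at most $h$.

An alarm *occurs* if it lies in $A$. Alarms of types 2 and 3 meet each track in at most two sites.

Give an alarm $O$ the weight $\omega(O)=|O|/100$ if it has type 1, and $\omega(O)=|O|$ otherwise. By (E2),
$$\sum_O p^{\omega(O)}=O(Wh)\big(p^{2k}+\ell h\,p^{1.94k-1}+p^{1.84k}\big)\le1.\tag{3}$$
This is the only use of darkness in this section.

**Lemma 12.** *Suppose that $\mathcal G$ holds, and let $F$ be a fitting history with $N(F)\le n+T$. For every grow site of $F$, some alarm occurs all of whose sites are within horizontal distance $2\ell$ of it.*

*Proof.* Suppose this fails for a grow site in column $x_*$. By Lemma 9 the zones of $F$ are admissible. Take a wall for the non-heavy classes in $[x_*-\ell,x_*)$, and let $x_1$ be the first column of its middle third. Put
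$$\Delta=\{(x,y):0\le y\le h,\ x\ge x_1,\ x+Dy\le x_*+Dh\}.$$
This set contains the grow site and lies within horizontal distance $\ell$ of it.

There is no $m$-cluster in $A\cap\Delta$, and there is at most one spark $z$ with $z+S\subset\Delta$. Let $\Gamma=\Gamma(z)$ if this spark exists, and $\Gamma=\varnothing$ otherwise.

Let $u$ be the first site of $F\cap\Delta$ that is either a grow site, or is neither heavy nor in $\Gamma$. Every earlier site of $F\cap\Delta$ is heavy or in $\Gamma$. So the part of the rule of $u$ that lies in $\Delta$ is tame. By (2), this part includes the message of $u$, if it has one.

If $u$ is a compute site, Lemma 6(b) and the uniqueness of the spark give $u\in\Gamma$. This contradicts the choice of $u$.

If $u$ is a grow site, Lemma 6(a) shows that its message is $z(0,t)+C_*$, with $\mathsf c_k$ legitimate at $(0,t)$. Here $t\le h$. By (E1), an alarm of type 3 occurs within horizontal distance $2\ell$ of $x_*$, a contradiction.

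Finally, suppose that $u$ is a front site. Its class is not heavy, so Lemma 10 gives $u_1\ge x_1+\ell_1$. Its long tail therefore lies in $\Delta$, and hence in $A\cup\Gamma$. By Lemma 6(c), at least $m$ of these $2m$ sites lie in $A$. They form an $m$-cluster, again a contradiction. ∎

**Lemma 13.** *The probability that $\mathcal G$ holds and some fitting history has cost at least $n$ is at most $p^{0.98\beta n}\le e^{-2.94\mu\phi}$.*

*Proof.* Pass to an initial segment of the history with cost in $[n,n+T]$. In each of $n$ paid tracks, choose a listed tail contained in $A$. If it is long, it contains an occurring alarm of type 1, and we replace it by its last $\beta$ sites. If it is short, it belongs to a grow site, and Lemma 12 applies.

We obtain $n$ short tails contained in $A$, in distinct tracks. Each has an occurring alarm within horizontal distance $3\ell$ of its right end.

Choose a maximal subfamily of these tails whose right ends are more than $7\ell$ apart horizontally. Let $O_1,\dots,O_r$ be the corresponding alarms, where $1\le r\le n$. They are disjoint, and each short tail meets at most one of them. Each of the $n$ right ends is within horizontal distance $10\ell$ of one of these alarms. Given the alarms, there are therefore $O(n\ell h)\le p^{-433}$ choices for each tail.

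Let $U_1$ be the union of the chosen alarms of type 1, and $U_2$ the union of the others. At least $(\beta-2)n$ sites of the tails lie outside $U_2$. So the total number of sites in the tails and alarms is at least
$$|U_2|+\max\{(\beta-2)n,\,|U_1|\}\ \ge\ 0.99(\beta-2)n+\sum_{i=1}^r\omega(O_i).$$
All these sites lie in $A$. By (3), the probability in question is at most
$$\sum_{r=1}^n\Big(\sum_Op^{\omega(O)}\Big)^r p^{\,0.99(\beta-2)n-433n}\le p^{0.98\beta n}.\qquad∎$$

### 5.4 Completion of the proofs

*Proof of Proposition 8.* For each $u\in[A]\setminus A$, fix a rule $X_u$ that infects it at its infection time. The *parents* of $u$ are the sites of $(u+X_u)\setminus A$. Let $F(v)$ be the history consisting of $v$ and its ancestors, ordered by infection time. It is connected by steps of length at most $D$.

Call $v$ *large* if $N(F(v))\ge n$, or if $F(v)$ contains a site at horizontal distance at least $W$ from $v$. Call $v$ *minimal* if it is large and none of its parents is.

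Suppose that $v$ is minimal. For each parent $w$, Lemma 9 shows that $F(w)$ meets fewer than $n$ rows. So $F(v)$ lies within vertical distance $Dn$ and horizontal distance $W+D$ of $v$. After translating $v$ to $(0,h/2)$, the history $F(v)$ fits.

If its cost is less than $n$, then its zones are admissible and it crosses an interval of $W$ columns. By Lemma 10 this is impossible on $\mathcal G$. So either $\mathcal G$ fails or the event of Lemma 13 occurs. Thus a minimal site at $v$ forces an event that depends only on the corresponding translate of $B$ and has probability at most
$$2e^{-2.94\mu\phi}.\tag{4}$$

We treat the torus by extending $A$ periodically to $\mathbb Z^2$. In both settings, whp $0\notin A$ and $A$ has no $m$-cluster within distance $20W$ of the origin. Indeed, $W^2p^m\to0$, and on a torus with $L\le D$ the set $A$ is whp empty. Assume that this event holds.

Every rule contains an $m$-cluster. So on a torus with $L\le10W$ no new site is ever infected, and there is no percolation. On a larger torus $B$ embeds, so (4) is valid.

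Now suppose that $0\in[A]$. The first site of $F(0)$ has its whole rule in $A$, so it is at distance more than $W$ from the origin. Either its horizontal distance is at least $W$, or $F(0)$ meets at least $W/D\ge n$ rows. In both cases the origin is large, so $F(0)$ contains a minimal site.

On the torus there are $L^2$ positions for this site, up to periodicity. On $\mathbb Z^2$, if $\tau\le L$, it lies within distance $DL$ of the origin. Since $L^2\le e^{2.8\mu\phi}$, the proposition follows from (4) and a union bound. ∎

*Proof of Theorem 1.* Use the clock of Lemma 4. Propositions 7 and 8 give the statements about $\tau$ and $L_c$.

For a constant $a>0$ and $L=\lfloor e^{a\mu\phi}\rfloor$, we have $p=(a\mu+o(1))(\log\log L)^2/\log L$. For bright $p$ and $a=1.2$ we have $p_c(L)\le p$. For dark $p$ and $a=1.4$ we have $p_c(L)\ge p$. This gives the last assertion. ∎

*Proof of Corollary 3.* Propositions 7 and 8 hold for every clock, and both $\mathcal U$ and $\mu$ are computable from the clock. Given a Turing machine, build a clock that simulates it and lights cell $0$ permanently if and when it halts.

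If the machine halts, all small $p$ are bright, so every limit point is at most $1.2\mu$. Otherwise all $p$ are dark, so every limit point is at least $1.4\mu$. An approximation within $5\%$ would therefore decide the halting problem. ∎

## 6. Three and more dimensions

Fix $d\ge3$. Use the clock of Lemma 4, with $k=200d$, $H=2$ and no heavy classes. Identify $\mathbb Z^2$ with the span of $e_1$ and $e_2$. The notions of Section 2 then apply in every parallel plane.

Define the *rods* $I_i^\pm=\{\pm e_i,\pm2e_i,\dots,\pm2me_i\}$. The family consists of the following rules.

- **(R1)** $I_i^\pm\cup I_j^\pm$, for $i\ne j$ and all four choices of signs.
- **(R2)** $X\cup I_d^-$, for $X\in\mathcal V_2$.
- **(R3)** $(a+C_*)\cup I_d^-$, for $a\in[1,2m]^{d-1}\times\{0\}$.

Every rule meets every coordinate hyperplane, so the directions $\pm e_i$ are stable. By (R1), no other direction is stable. Define $D$, clusters, parents and $F(v)$ for this family as before. A *layer* is a hyperplane on which $x_d$ is constant.

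### 6.1 Bright densities

Let $p$ be bright and $n=\lceil p^{-330}\rceil$. Require $A$ to contain the $O(n)$ sites of $[1,n]^d$ that have at most one coordinate greater than $2m$. By induction on the sum of the coordinates, (R1) then fills the cube.

Consider the next cross-section $[1,n]^{d-1}\times\{a\}$, with the $2m$ cross-sections below it full. There (R2) acts as $\mathcal V_2$. Away from its boundary, the cross-section contains at least $cp^2n^{d-1}\ge cp^{2-1.1k}$ independent copies of the event of Lemma 5. So a signal appears, except with probability $\exp(-cp^{2-0.1k})$.

Rule (R3) then infects a $(d-1)$-dimensional cube of side $2m$. Rule (R1) extends it to the whole cross-section, one direction at a time. Hence, with probability $p^{O(n)}$, the box
$$[1,n]^{d-1}\times[1,n'],\qquad n'=\lceil p^{-3m}\rceil,$$
is filled using only its own sites.

Let $L=\lceil\exp(n\log^2(1/p))\rceil$. Whp the torus $\mathbb Z_L^d$ contains such a box. Whp, also, every axis-parallel segment of $n'$ sites contains $2m$ consecutive sites of $A$; the failure probability is at most $dL^d\exp(-cp^{-m})$.

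On this event, consider a full box with all sides at least $2m$ and with side at least $n'$ in direction $e_i$. It grows in every direction $e_j$ with $j\ne i$. Indeed, each line parallel to $e_i$ on the new face contains $2m$ consecutive infections, and (R1) extends them along the line. So the torus percolates, and
$$\log L_c\le p^{-330-o(1)}.\tag{5}$$

### 6.2 Dark densities

Now let $p$ be dark and $n=\lceil p^{-360}\rceil$. Call $v$ *large* if $F(v)$ contains a site at $\ell^\infty$-distance at least $n$ from $v$. Call it *minimal* if it is large and none of its parents is.

If $v$ is minimal, then $F(v)$ and all its rules lie in $B=v+[-2n,2n]^d$. Moreover, for some $i$, the history meets at least $n/D$ hyperplanes $\{x_i=a\}$.

We consider only sparks $z$ with $z+S\subset B$. The *tube* of $z$ is the union of the sets $z(j,t)+E$ over $0\le t\le4n$ and $0\le j\le s(t)$. It contains $\Gamma(z)\cap B$. Since $s(t)=O(\log t)$ and $z(j,t)$ is affine in $(j,t)$, only $O(n\log n)$ points have a tube within distance $D$ of a given tube.

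Call $\{x_i=a\}$ *bad* in the following cases.

- For $i<d$: it contains an $m$-cluster of $A\cap B$.
- For $i=d$: the slab $B\cap\{a-2m\le x_d\le a\}$ contains an $m$-cluster of $A$, or two distinct sparks whose tubes are within distance $D$, or an echo in $A$ of duration at most $4n$.

By (E2), and since $n^d=O(p^{-1.8k})$, a given hyperplane is bad with probability at most
$$O(n^{d-1})\big(p^m+n\log n\cdot p^{1.94k-1}+p^{1.84k}\big)\le p.$$

**Lemma 14.** *If $v$ is minimal, then every hyperplane $\{x_i=a\}$ that meets $F(v)$ is bad.*

*Proof.* Let $i<d$. The rule of the first site of $F(v)$ in the hyperplane has a rod in that hyperplane. This rod lies in $A$, so the hyperplane is bad.

Let $i=d$, and suppose that the hyperplane is not bad. We claim that every site $u$ of $F(v)$ in the slab is infected by (R2) and lies in $\Gamma(z)$ for a spark $z$ in its own layer.

We use induction along the history. The parents of $u$ in its own layer are within distance $D$ of each other. By induction and the separation of tubes, they all lie in a single $\Gamma(z)$, if there are any.

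A rule (R1) has a rod in the layer of $u$. The set $\Gamma(z)$ is planar, and by Lemma 6(c) it has no two adjacent sites. So at least $m$ sites of the rod would lie in $A$, which is excluded. A rule (R3) would produce an echo, by Lemma 6(a) and (E1), and this is also excluded. So the rule is (R2), and Lemma 6(b) proves the claim.

Now take $u\in F(v)$ with $u_d=a$. The rod $u+I_d^-$ lies in the slab, so it is not contained in $A$. It therefore contains some $u'\in F(v)$. By the claim, $u$ and $u'$ lie in the tubes of two sparks in different layers. These tubes are within distance $D$, a contradiction. ∎

A minimal site thus forces $n/D$ parallel bad hyperplanes. Among them are $cn$ whose badness depends on disjoint sets of sites. For given $v$, this has probability at most
$$d\,2^{4n+1}p^{cn}\le e^{-2dn}.$$

Let $L\le e^n$, and extend $A$ periodically. Since $n^dp^m\to0$, whp $0\notin A$ and $A$ has no $m$-cluster within distance $20n$ of the origin. Every rule contains a rod. So if $L\le10n$, no new site is infected.

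If $L>10n$, then $B$ embeds in the torus. As in Section 5.4, percolation makes the origin large, and so produces a minimal site. This has probability at most $L^de^{-2dn}=o(1)$. Hence
$$\log L_c\ge p^{-360}.\tag{6}$$

Bright and dark densities both accumulate at $0$, so (5) and (6) prove Theorem 2. ∎
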